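\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathbb H}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}

\title{Complex Rational Homology Six-Spheres with\\
Three-Manifold Groups and Arbitrary Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every closed oriented three-manifold $N$, every finite abelian group $B$ and every $r\geq1$, we construct compact complex threefolds with fundamental group $\pi_1(N)$, second homology $\Z^{b_1(N)+r-1}\oplus B$ and Euler characteristic $2r$. It follows that every rational homology six-sphere has the integral homology of a complex threefold. It also follows that the group of any integral homology three-sphere is the group of a complex integral homology six-sphere. The threefolds have algebraic dimension zero. They are assembled from a Kleinian quotient of $SL_2(\C)$ and $\C^*$-bundles over rational surfaces.
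\end{abstract}

\section{Introduction}

\subsection*{Background and main results}

The integral homology of a rational homology six-sphere has the form
\begin{equation}\label{eq:shape}
 (H_0,\ldots,H_6)\simeq(\Z,\ A,\ B,\ B,\ A,\ 0,\ \Z)
\end{equation}
with $A$ and $B$ finite abelian. The first complex example is Alp\"oge's six-sphere \cite{Alpoge}; see also \cite{Engel,LR,Via}. Wang \cite{Wang} realized $(A,B)=(0,\Z/2)$. Yang \cite{Yang} constructed two families with Euler characteristic $2r$, with fundamental groups $\Z/2$ and $\Z/3$, and with torsion $\Z/r\oplus\Z/2$ and $\Z/3r$ in $H_2$. For $r=1$ they realize $(\Z/2,\Z/2)$ and $(\Z/3,\Z/3)$.

All these threefolds are fibred by complex two-tori over $\Pone$. Other logarithmic transforms give other fundamental groups, but the group of such a fibration is always an extension of a two-orbifold group by an abelian group. This excludes, for example, every closed hyperbolic three-manifold group. We give up the fibration and prescribe the fundamental group, the torsion and the Euler characteristic independently.

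\begin{theorem}[Realization]\label{thm:main}
Let $N$ be a closed connected oriented three-manifold, let $B$ be a finite abelian group, and let $r\geq1$. There is a compact connected complex threefold $X$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\pi_1(X)\simeq\pi_1(N)$ and $e(X)=2r$.
\item $H_2(X;\Z)\simeq\Z^{b_1(N)+r-1}\oplus B$ and $H_3(X;\Z)\simeq B$.
\item $X$ has algebraic dimension zero, is not in Fujiki's class $\mathcal C$, and carries an effective holomorphic $\C^*$-action.
\end{enumerate}
Moreover, $X$ can be chosen so that its smooth manifold carries uncountably many pairwise non-biholomorphic complex structures.
\end{theorem}

Taking $N$ to be a connected sum of lens spaces, a lens space, or an integral homology sphere gives the following.

\begin{corollary}[Complex homology spheres]\label{cor:main}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
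\item For every pair $(A,B)$ of finite abelian groups, \eqref{eq:shape} is the homology of a compact complex threefold.
\item If $A$ is cyclic, the threefold can be chosen with fundamental group $A$.
\item The group of every integral homology three-sphere is the fundamental group of a compact complex threefold with the integral homology of $S^6$.
\end{enumerate}
\end{corollary}

Part (a) is optimal: Poincar\'e duality is the only restriction on the homology groups of a complex rational homology six-sphere. We do not determine all possible fundamental groups; see the questions at the end.

\subsection*{The construction}

Engel \cite{Engel} describes Alp\"oge's threefold by means of a $\C^*$-bundle over a rational elliptic surface, divided by a lifted automorphism. Related constructions with K3 surfaces appear in \cite{K3}. We replace the automorphism by a cycle of isomorphisms and $\C^*$-cobordisms between rational surfaces. Two of the cobordisms are birational cobordisms in the sense of W{\l}odarczyk \cite{Wlo}, and each contributes one fixed point. The third is a modification of $\Gamma\backslash SL_2(\C)$, where $\Gamma$ uniformizes a two-string tangle in $N$ minus a ball. It is a variant of Guillot's compactification \cite{Guillot}, and it carries the fundamental group. A logarithmic transform kills the loop around the cycle.

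The basic isomorphism exchanges the rulings of $\Pone\times\Pone$ blown up at points of the diagonal. This is the geometry of Katz's middle convolution \cite{Katz,Simpson} and of the Weyl group action on blowdown structures \cite{Rains}. The main observation is that the Kleinian cobordism acts on these surfaces by the same reflection formula. Closing the cycle then reduces to two linear problems. An integral divisor class must return to itself, and a real period must return to its negative. The group $B$ is the cokernel of the first problem.

\subsection*{Organization}
Sections~\ref{sec:lattice} and~\ref{sec:periods} solve the two linear problems. Section~\ref{sec:local} constructs the surfaces and cobordisms, and Section~\ref{sec:global} glues them. Section~\ref{sec:moduli} treats algebraic dimension and moduli. Section~\ref{sec:top} computes the topology.

\section{Lattices and cycles of moves}\label{sec:lattice}

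Fix an odd integer $a=2\alpha+1\geq3$ and put $a'=a+2=2\alpha'+1$. The value of $a$ will be supplied by Lemma~\ref{lem:tangle}.

\subsection{Configurations and moves}

A \emph{configuration} consists of $k\geq5$ disjoint finite sets, called \emph{lines}. Their elements $p$, called \emph{particles}, have integer \emph{masses} $a_p\geq1$. In Section~\ref{sec:local}, lines become fibres of a ruled surface and particles become centres of blow-up. A particle is a \emph{single} if $a_p=1$ and a \emph{cluster} otherwise. Each line has at least two particles, including a distinguished single, its \emph{base}. The other particles are \emph{proper}. Let $\ell_i\geq2$ be the total mass of line $i$.

Put
\[
 \Lambda=\Bigl(\Z f\oplus\bigoplus_p\Z e_p\Bigr)\Big/
 \Bigl\langle f-\sum_{p\in i}a_pe_p:\ 1\leq i\leq k\Bigr\rangle .
\]
Every $D\in\Lambda$ is uniquely $cf+\sum b_pe_p$ with $p$ running over the proper particles. Let $\Lambda_c\subset\Lambda$ consist of the classes
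\[
 v=(k-2)df-\sum_pn_pe_p,\qquad \sum_{p\in i}n_p=d\quad\text{for every line }i,
\]
with $d,n_p\in\Z$. These integers are determined by $v$. Indeed, $v=0$ gives $n_p=a_pd/\ell_i$ and $d\sum1/\ell_i=(k-2)d$, hence $d=0$. The \emph{degree} $d$ and the $n_p$ with $p$ proper are therefore free coordinates on $\Lambda_c$, which has finite index in $\Lambda$. The pairing
\[
 D\cdot v=cd+\sum_p b_pn_p/a_p
\]
respects the relations of $\Lambda$ and is symmetric on $\Lambda_c$. When lines are adjoined, we extend $v$ by $n_p=0$ on the new proper particles unless stated otherwise. This preserves the pairing.

The \emph{move along $v$ with coefficient $\rho$} is the substitution
\begin{equation}\label{eq:move}
 D\longmapsto D+\rho v,\qquad\text{subject to}\qquad D\cdot v+\tfrac12\rho\,v^2=0 .
\end{equation}

A \emph{section} is a class $C\in\Lambda_c$ with $d=1$ and all $n_p\in\{0,1\}$. It \emph{selects} one particle on each line. If $J$ is the set of selected proper particles, we write $C=C_J$. Then $C_J^2=-2+\sum_{p\in J}(1-1/a_p)$. Adding $\rho C_J$ has the following effect on coordinates:
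\begin{equation}\label{eq:rule}
 c\mapsto c+(|J|-2)\rho,\qquad
 b_p\mapsto\begin{cases}
 b_p-\rho,&p\in J,\\
 b_p+a_p\rho,&\text{the base of the line of $p$ is selected},\\
 b_p,&\text{otherwise}.
 \end{cases}
\end{equation}

Three kinds of move will be realized geometrically.
\begin{itemize}
\item \emph{Spherical}: $v$ is a section selecting either no cluster or exactly two clusters, of the same mass.
\item \emph{Hyperbolic}: $v$ is a section selecting exactly four clusters, of masses $a,a,a',a'$.
\item \emph{Hypergeometric}: $v=C_1+\cdots+C_m$ is a sum of sections. On one line they all select the same cluster $p$, of mass $m$. On a second line they select distinct singles $q_1,\ldots,q_m$. On a third, $C_1,\ldots,C_{m-1}$ select a single $s$ and $C_m$ selects another single $s'$. On each remaining line they select a common single. Here $v^2=-2$.
\end{itemize}
We multiply the equation in \eqref{eq:move} by $aa'$ for a hyperbolic move, and by $m$ for a spherical move with two clusters of mass $m$. All equations then have integer coefficients. In spherical and hypergeometric equations, $\rho$ has coefficient $-1$.

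\subsection{Cycles}

We start with eight lines. The first carries proper particles $0$ and $0'$, and each of the others carries one of the proper particles $1,\ldots,7$. The masses are
\[
\begin{array}{c|ccccccccc}
 p&0&0'&1&2&3&4&5&6&7\\ \hline
 a_p&a&2&a&a&a'&a'&2&1&1
\end{array}
\]
A \emph{cycle} consists of an enlargement of this configuration by further lines, a permutation $\pi$ of the particles preserving lines and masses, and a sequence of moves $v_1,\ldots,v_n$. The first nine moves are the following sections $C_J$, except that they may select other singles on the additional lines:
\[
\begin{array}{c|ccccccccc}
 t&1&2&3&4&5&6&7&8&9\\ \hline
 J&1,2,3,4&1,2&3,4&\varnothing&0,1&0,2,6&{*},3&{*},4,7&0',5
\end{array}
\]
During moves 7 and 8 the particles $0,0'$ are merged into one cluster $*$ of mass $a'$. These two moves take place in $\Lambda_*=\Lambda/\Z(e_0-e_{0'})$, where $b_*=b_0+b_{0'}$. Afterwards the class is lifted to $\Lambda$, which involves an arbitrary integer $\sigma$. Thus $D_t=D_{t-1}+\rho_tv_t$, except that
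\[
 D_8=D_6+\rho_7C_{\{0,3\}}+\rho_8C_{\{0,4,7\}}+\sigma(e_{0'}-e_0).
\]
Move 1 is hyperbolic and moves 2--9 are spherical. Define
\[
 \Psi:\Lambda\oplus\Z^n\oplus\Z\longrightarrow\Lambda_c\oplus\Z^n
\]
by sending $(D_0,(\rho_t),\sigma)$ to $\pi D_n-D_0$ and to the left sides of the $n$ move equations. We call the coordinates of $\pi D_n-D_0=0$ the \emph{closing equations}. An unknown occurring with coefficient $\pm1$ in an equation can be eliminated together with that equation, without changing the kernel or the cokernel.

A cycle is \emph{admissible for $B$} if all moves after the first are spherical or hypergeometric, if $\coker\Psi\simeq B$, and if $\ker\Psi\simeq\Z$ is generated by a solution $(L_t)$ satisfying the following conditions.
\begin{enumerate}[label=(L\arabic*)]
\item At every stage, $b_p$ is prime to $a_p$ for every cluster $p$.
\item $\rho_1=1$, and $L_0$ has $2b_p\equiv1\pmod{a_p}$ for $p=1,2,3,4$.
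\item $L_6$ and $L_8$ have $b_0=\alpha$ and $b_{0'}=1$.
\end{enumerate}

The next lemma allows us to use more general moves in the search for such a cycle.

\begin{lemma}[Expansion of a move]\label{lem:expand}
Suppose that $\pi=1$, and let $v$ be a move after the ninth with $a_p\mid n_p$ for all $p$. After adjoining lines of singles, one can replace $v$ by a sequence of spherical and hypergeometric moves so that the new system reduces to the old one by elimination.
\end{lemma}

\begin{proof}
Let $\delta,\delta_p$ be the basis of $\Lambda_c$ corresponding to the coordinates $d,n_p$. We adjoin proper singles $s_1,s_2,\ldots$ and moves $w_1,w_2,\ldots$ with $n_{s_j}(w_j)=1$ and $n_{s_i}(w_j)=0$ for $i>j$. Say that a proper single $s$ \emph{represents} a class $u$ if $\delta_s\equiv u$ modulo the $w_j$. A construction can be repeated on fresh lines as often as needed.

A new single $s$ with the move $C_{\{s\}}$ represents $-\delta$. If $J$ consists of singles on distinct lines representing $-\delta,u_1,\ldots,u_l$, then a new single $s$ with the move $C_{J\cup\{s\}}$ represents $-\sum u_i$. So the classes representable by new singles form a group, which contains $\delta$ and the $\delta_p$ for proper singles $p$. For a cluster $p$ of mass $m$, adjoin a line with proper singles $q_1,\ldots,q_m$ and the moves $C_{\{q_j\}}$. Then adjoin $s'$ with the hypergeometric move $m\delta+m\delta_p+\sum\delta_{q_j}+\delta_{s'}$. This $s'$ represents $-m\delta_p$.

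Hence we can arrange that the last single $s_h$ represents $v-\delta$. Put $w_{h+1}=C_{\{s_h\}}$. Then $v=\sum\gamma_jw_j$ with $\gamma_j\in\Z$ and $\gamma_{h+1}=1$. Replace $v$ by $w_1,\ldots,w_{h+1}$.

By triangularity, the closing equations of the $s_i$ force the coefficient of $w_j$ to be $\gamma_j\rho$ for a single unknown $\rho$. The new unknowns $b_{s_i}$ occur only in the new move equations, and the first $h$ of these eliminate them. The last one can be replaced by the sum of all $h+1$ with weights $\gamma_j$. That sum is $D\cdot v+\frac12\rho v^2=0$.
\end{proof}

\begin{proposition}[An admissible cycle]\label{prop:cycle}
For every finite abelian group $B$ there is a cycle with $\pi=1$ that is admissible for $B$.
\end{proposition}

\begin{proof}
First let $B=0$. Append two moves whose nonzero coordinates are
\[
 v_{10}:\ d=1-\alpha,\ n_1=a,\ n_6=-\alpha;\qquad
 v_{11}:\ d=1+\alpha',\ n_3=a',\ n_7=-\alpha'.
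\]
There are now $22$ unknowns and $21$ equations. We solve the homogeneous system over an arbitrary field. Write $\rho=\rho_1$ and $u=\rho_{10}$.

The closing equations of $5$ and $0'$ give $\rho_9=\sigma=0$. Those of $6,2,1$ give
\[
 \rho_6=\alpha u,\qquad \rho_2=-\rho-\alpha u,\qquad \rho_5+\rho_6=-u.
\]
Those of $7,4,3$ give the analogous formulas with $\alpha'$ and $\rho_{11}$. The equation of $0$ then gives $\rho_{11}=-u$. Using also the degree equation, we obtain
\[
 \rho_3=-\rho+\alpha'u,\qquad \rho_4=\rho+2\alpha u .
\]
Let $c,b_p$ be the coordinates of $D_0$, and put $\beta=b_1+b_2-\rho$ and $\beta'=b_3+b_4-\rho$. By \eqref{eq:rule}, the first four move equations are
\begin{align*}
 aa'(c+\rho)+a'\beta+a\beta'&=0, &
 a(c+2\rho)+\beta-\rho&=\rho_2,\\
 a'(c+2\rho+2\rho_2)+\beta'-\rho&=\rho_3, &
 c+2\rho&=\rho_4 .
\end{align*}
The last three give
\[
 c+\rho=2\alpha u,\qquad \beta=-\alpha u-a(\rho+2\alpha u),\qquad \beta'=\alpha'u+a'\rho .
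\]
The first then reads $(a\alpha'-a'\alpha)u=0$. Since $a\alpha'-a'\alpha=1$, we have $u=0$.

Suppose also that $\rho=0$. Then all coefficients vanish, $c=0$, $b_2=-b_1$ and $b_4=-b_3$. Moves 5, 6 and 10 give $b_0=-b_1$, $ab_6=2b_1$ and $b_1=\alpha b_6$. Hence $b_6=b_1=b_0=0$. Likewise moves 7, 8 and 11 give $b_7=b_3=b_*=0$. So $b_{0'}=0$, and move 9 gives $b_5=0$.

The kernel thus has dimension at most one over every field. Therefore $\Psi$ is surjective over $\Z$, with kernel of rank one. By substitution, the kernel is generated by the solution with $(\rho_1,\ldots,\rho_4)=(1,-1,-1,1)$, all other coefficients zero, and initial class
\[
\begin{array}{cccccccccc}
 c&b_0&b_{0'}&b_1&b_2&b_3&b_4&b_5&b_6&b_7\\ \hline
 -1&\alpha&1&\alpha+1&\alpha+1-2a&\alpha'+1&\alpha'+1&1&2&0
\end{array}
\]
Here $L_t=L_0$ for $t\geq4$. For $p=1,\ldots,4$ we have $2b_p\equiv\pm1\pmod{a_p}$ at all stages, and $b_*=\alpha'$. Conditions (L1)--(L3) follow.

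Now let $B=\bigoplus\Z/m_j$. For each $j$ adjoin a line with a cluster $p_j$ of mass $m_j$, and append a move with $d=1$ and $n_{p_j}=m_j$. The unknown $b_{p_j}$ occurs only in the equation of this move, with coefficient one, so we eliminate both. The closing equation of $p_j$ is $m_j$ times the coefficient of the move. The resulting system is block triangular, with diagonal blocks the previous surjective system and $\operatorname{diag}(m_j)$. Its cokernel is $B$ and its kernel is unchanged. The generator has $b_{p_j}=-c=1$, so (L1) persists.

Finally apply Lemma~\ref{lem:expand} to each move after the ninth.
\end{proof}

\section{Periods}\label{sec:periods}

A \emph{period} is an element $\theta=\sum_pa_p\theta_pe_p$ of $\Lambda\otimes\R$, the sum running over all particles. The \emph{positions} $\theta_p$ are defined up to translating the lines by amounts with sum zero. For a section $C$, the number $\theta\cdot C$ is the sum of the selected positions. We identify $\Lambda_*\otimes\R$ isometrically with the subspace $\theta_0=\theta_{0'}$. Moves on periods are defined by \eqref{eq:move}, with real coefficients which we denote by $\lambda$.

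For a hypergeometric move put $\mu_j=\theta\cdot C_j$ for $j<m$ and $\mu_m=\theta\cdot C_m+\theta_s-\theta_{s'}$. The move equation $\lambda=\theta\cdot v$ gives
\begin{equation}\label{eq:mu}
 m\mu_j=\lambda+\theta_s-\theta_{s'}+\sum_l(\theta_{q_j}-\theta_{q_l}).
\end{equation}

\begin{proposition}[Antiperiodic periods]\label{prop:periods}
There are a cycle admissible for $B$ and periods $\theta^0,\ldots,\theta^n$ with the following properties.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item Move $t$ takes $\theta^{t-1}$ to $\theta^t$ with a coefficient $\lambda_t\neq0$, and $\pi\theta^n=-\theta^0$.
\item Particles on a common line have distinct positions, except that $\theta^t_0=\theta^t_{0'}$ for $t=6,7,8$.
\item At each hypergeometric move, $\mu_j\notin\{0,\lambda_t\}$ for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the cycle constructed in Proposition~\ref{prop:cycle}. Let $n_0$ be its length, and let $d_t\geq1$ denote the degree of move $t$.

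\emph{Step 1: the coefficients.} Put
\begin{equation}\label{eq:sym}
 \theta^t=\frac12\Bigl(\sum_{j\leq t}\lambda_jv_j-\sum_{j>t}\lambda_jv_j\Bigr).
\end{equation}
Then $2(\theta_0^t-\theta_{0'}^t)=\pm\lambda_5/a\pm\lambda_6/a\pm\lambda_9/2$, and the three signs agree exactly for $t=6,7,8$. Restrict to the hyperplane $2\lambda_5+2\lambda_6+a\lambda_9=0$. None of the following linear forms vanishes identically on it:
\begin{itemize}
\item the $\lambda_t$, and $\theta^t_0-\theta^t_{0'}$ for $t\neq6,7,8$;
\item the degrees of the $\theta^t$, and the differences of position between a proper particle and its base, since these involve $\lambda_4$;
\item the remaining differences $\theta_{q_j}-\theta_{q_l}$, since these involve the coefficient of $C_{\{q_j\}}$;
\item the right side of \eqref{eq:mu} and its difference with $m\lambda$, since these involve $\lambda_4$.
\end{itemize}
Choose even integers $\lambda_t$ at which all these forms exceed $3$ in absolute value. It remains to satisfy the move equations.

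\emph{Step 2: auxiliary moves.} Take $K$ with $2K>\sum d_t|\lambda_t|$ and put $n=n_0+2K$. For $n_0<t\leq n$, adjoin a line with one proper single $z_t$, and set $v_t=C_{\{z_t\}}$ and $\lambda_t=(-1)^t$. Redefine $\theta^t$ by \eqref{eq:sym}. On the old lines, differences of position are unchanged for $t\leq n_0$. For later $t$ they are within $1$ of their values at $n_0$. On a new line the difference is within $2$ of one of the degrees in Step~1. So (P2) holds.

\emph{Step 3: sign vectors.} Call $\epsilon\in\{\pm1\}^n$ \emph{balanced} if $\sum\epsilon_td_t\lambda_t=0$ and its first $n_0$ entries have the form $(+,\ldots,+,-,\ldots,-)$, constant patterns included. We claim that balanced vectors span the hyperplane orthogonal to $(d_t\lambda_t)$.

By the choice of $K$, each initial pattern has a balanced extension, and in it the numbers $\epsilon_t\lambda_t$ with $t>n_0$ take both signs. Let $y$ be orthogonal to all balanced vectors. Permuting those numbers shows that $y_t\lambda_t$ is constant for $t>n_0$. After subtracting a multiple of $(d_t\lambda_t)$, we may assume $y_t=0$ for $t>n_0$. Then $y$ is orthogonal to all the initial patterns, so $y=0$. This proves the claim.

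\emph{Step 4: exchanged particles.} For each balanced $\epsilon$ adjoin two lines. Each consists of a base $s^+$ and a single $s^-$, which $\pi$ interchanges. On these lines let $v_t$ have $n_{s^{\epsilon_t}}=d_t$. This does not change the kind of any move. Define $\theta^t$ by \eqref{eq:sym} plus a term $h(e_{s^+}-e_{s^-})$ for each new line, with $h\in\R$ to be chosen. By balance, $\pi$ fixes $\sum\lambda_tv_t$. Hence $\pi\theta^n=-\theta^0$.

Let $g_t$ be the left side of the unscaled equation \eqref{eq:move} for move $t$ when all $h$ vanish. For these periods,
\[
 2\sum_t\lambda_tg_t=\sum_t\bigl((\theta^t)^2-(\theta^{t-1})^2\bigr)=0 .
\]
For general $h$ the move equations are $g_t+d_t\sum h\epsilon_t=0$, summed over the new lines. They are solvable by Step~3. Since each $\epsilon$ is used twice, we can take every $h$ irrational. Then $s^+$ and $s^-$ never have the same position. This gives (P1) and (P2), and (P3) follows from \eqref{eq:mu} and Step~1.

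\emph{Step 5: the integral system.} The unknown $b_{z_t}$ occurs only in the equation of move $t$, with coefficient one. The closing equation of $z_t$ is $\rho_t=0$. This eliminates the auxiliary moves. The closing equation of $s^-$ is
\[
 b_{s^-}+\sum_{\epsilon_t=+1}d_t\rho_t=0,
\]
and it eliminates $b_{s^-}$. It says that $e_{s^+}$ and $e_{s^-}$ have equal coefficients when the selection passes from $s^+$ to $s^-$. The remaining move equations are therefore the same as if $s^+$ were always selected. So $\Psi$ reduces to the original system, and the cycle is still admissible for $B$.
\end{proof}

\section{Local models}\label{sec:local}

\subsection{The rational surfaces}

Fix distinct points $x_1,\ldots,x_k\in\Pone$, one for each line. Let $F\to\Pone$ be the projective completion of $\Omega^1(x_1+\cdots+x_k)$, with section at infinity $\Delta$. The residue is a coordinate on $E_i\setminus\Delta$, where $E_i$ is the fibre over $x_i$.

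Let $\theta$ be a period, with an order on each set of particles sharing a position. For each $p$ on line $i$, in that order, blow up the subscheme of length $a_p$ supported at $\theta_p$ on the strict transform of $E_i$. Locally this is the ideal $(x,y^{a_p})$. The exceptional curve contains an $A_{a_p-1}$ point away from $E_i$. Let $e_p$ be the total transform of this reduced curve.

The strict transform of $E_i$ has class $f-\sum a_pe_p$ and square $-\ell_i$. Contract it to a point of type $\frac1{\ell_i}(1,1)$. Call the resulting surface $S=S(\theta)$ and put $U=S\setminus\Delta$. The ambiguity in the positions amounts to translation by a logarithmic one-form, so it does not affect $S$.

We regard $S$ as an orbifold and Weil divisor classes as orbifold line bundles. Then $\Cl(S)=\Z\Delta\oplus\Lambda$ and $\Cl(U)=\Lambda$. The local class at the singular point of a cluster $p$ is $b_p\bmod a_p$. For $v\in\Lambda_c$, the class $\bar v=d\Delta+v$ is orthogonal to $\Delta$, and its intersection number with $D$ is $D\cdot v$.

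The curve $\Delta$ has cone orders $\ell_i$. Its normal bundle $\mathcal N$ is its orbifold tangent bundle, which has negative degree. The unit circle bundle $\Sigma$ of $\mathcal N$ is a Seifert rational homology three-sphere.

\begin{lemma}[Topology of a surface]\label{lem:level}
Suppose that no base shares its position with another particle. In the orbifold sense, $U$ is simply connected, $H^2(U;\Z)=\Lambda$ and $H^3(U;\Z)=0$. The kernel of $H^2(U;\Z)\to H^2(\Sigma;\Z)$ is $\Lambda_c$.
\end{lemma}

\begin{proof}
Start with the affine line bundle over $\Pone\setminus\{x_i\}$ and add the exceptional curves in the order of blow-up. Each step adds a closed smooth divisor $\C/\mu_{a_p}$, which has $H^1=0$. The Gysin sequences give $H^3=0$. They also present $H^2$ by the classes of these divisors and the relations defining $\Lambda$. The curve of the base of line $i$ kills the loop around $x_i$.

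Restriction $\Lambda\to\Pic(\Delta)$ sends every $e_p$ on line $i$ to the $i$th cone point. Its kernel is generated by the differences $e_p-e_{p'}$ on a common line, and it sends a section to $\mathcal N^{-1}$. The kernel of $\Pic(\Delta)\to H^2(\Sigma;\Z)$ is generated by $\mathcal N$. This proves the last assertion.
\end{proof}

An isomorphism between neighbourhoods of $\Delta$ in two such surfaces is \emph{normalized} if it induces the identity on $\Delta$ and on $\mathcal N$.

\subsection{Exchange of rulings}

For a section $C$, let $\mathbf C$ be the orbifold $\Pone$ whose cone order at $x_i$ is the selected mass. Thus $\deg K_{\mathbf C}=C^2$. Suppose that $\mathbf C=\Omega/\Gamma$, where $\Gamma$ is a Kleinian group, possibly finite, with domain of discontinuity $\Omega$. Put
\[
 R_-=(\Omega\times\Pone)/\Gamma,\qquad
 R_+=(\Pone\times\Omega)/\Gamma,\qquad
 O=(\Omega\times\Omega)/\Gamma .
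\]
The set $O$ is a neighbourhood of the diagonal in both surfaces. We use coordinates $(\xi,\eta)$ on $\Pone\times\Pone$.

\begin{lemma}[The reflection formula]\label{lem:exchange}
Let the move along $C$ take $\theta_-$ to $\theta_+$ with coefficient $\lambda\neq0$. Suppose that in both periods each selected particle is first at its position, and that the unselected particles are ordered in the same way. Then there are birational morphisms $S(\theta_\pm)\to R_\pm$ which take $\Delta$ to the diagonal and contract the unselected curves to points of it. The identity of $O$ lifts to a normalized isomorphism of its two preimages, preserving the labels of the unselected curves.
\end{lemma}

\begin{proof}
Choose a rational vector field on $\Pone$ with all zeros and poles among the $x_i$, and let $h(\xi)\partial_\xi$ be its lift to $\Omega$. The expression
\begin{equation}\label{eq:form}
 -\lambda\Bigl(\frac{d\xi}{\xi-\eta}-\frac{dh}{2h}\Bigr)
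\end{equation}
is unchanged by a M\"obius change of coordinate $g$, because both terms change by $\frac12d\log g'$. It identifies $R_-$ with $F$ away from the $x_i$ and sends the diagonal to $\Delta$.

Let $m_i$ be the selected mass at $x_i$. Choose the coordinate so that the stabilizer acts by rotations about $\xi=0$. Let $o_i$ be the order of $h$ there, and put $\vartheta=\xi/(\xi-\eta)$. The fibre coordinate of $F$ is an affine function of $\vartheta$ which reduces to $-\lambda(\vartheta-o_i/2)/m_i$ over $x_i$.

The chart $(\xi,\xi-\eta)$ of $R_-$ has a point of type $\frac1{m_i}(1,1)$, whose exceptional curve is parametrized by $\vartheta$. The chart $(\xi,(\xi-\eta)^{-1})$ gives the singular chart of the blow-up of $(\xi^{m_i},\vartheta^{m_i})$. So $R_-$ is the surface constructed from the selected particles alone, at positions $\lambda o_i/2m_i$. The sum of these positions is $-\lambda C^2/2=\theta_-\cdot C$, as required.

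The same argument applies to $R_+$, with $\xi,\eta$ interchanged and $\lambda$ replaced by $-\lambda$. Relative to the selected particle, the point $\vartheta$ of $E_i$ has position $-\lambda\vartheta/m_i$ in $R_-$ and $\lambda(1-\vartheta)/m_i$ in $R_+$. The difference $\lambda/m_i$ is exactly the effect of adding $\lambda C$. Hence the unselected particles prescribe the same modification of $O$ on both sides. Finally, \eqref{eq:form} and its counterpart have the same leading term on the diagonal, so the isomorphism is normalized.
\end{proof}

\begin{corollary}[Spherical and hypergeometric moves]\label{cor:iso}
A spherical move satisfying the hypotheses of Lemma~\ref{lem:exchange} is induced by a normalized isomorphism $S(\theta_-)\simeq S(\theta_+)$, which acts on $\Lambda$ by \eqref{eq:move}. The same holds for a hypergeometric move if $\lambda\neq0$, all $\mu_j\notin\{0,\lambda\}$, and positions on each line are distinct in $\theta_-$ and in $\theta_+$.
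\end{corollary}

\begin{proof}
In the spherical case take $\Gamma$ finite cyclic, so that $O=R_-=R_+$. The isomorphism fixes $\Delta$ and the unselected $e_p$, which span $\bar C^\perp$ over $\Q$. It does not fix $f$. So it acts as the reflection in $\bar C$.

In the hypergeometric case, resolve the singular point of $p$. This replaces $p$ by singles $p_1,\ldots,p_m$ at the same position, in that order. Let $C_j$ now select $p_j$. The classes $C_1,\ldots,C_{m-1}$ are mutually orthogonal, and each meets $C_m$ once. The reflection in $v$ is therefore the composite of the spherical moves
\[
 C_1,\ldots,C_{m-1},\ C_m,\ C_{m-1},\ldots,C_1 .
\]
Their coefficients are $\mu_1,\ldots,\mu_{m-1},\lambda,\lambda-\mu_{m-1},\ldots,\lambda-\mu_1$, all nonzero.

A particle is first at the position where it has just arrived. We check that it is first whenever it leaves.
\begin{itemize}
\item The $p_j$ leave $\theta_p$ in order. Those with $j<m$ wait at the distinct positions $\theta_p-\mu_j$. All arrive at $\theta_p-\lambda$ in reverse order, which restores their original ordering.
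\item The $q_j$ with $j<m$ wait at the common position $\theta_{q_j}-\mu_j$ and leave it in reverse order. This position differs from every $\theta_{q_l}$ and $\theta_{q_l}-\lambda$.
\item While $s'$ moves, $s$ waits at $\theta_{s'}-\lambda+\mu_m$, which is neither of the positions of $s'$.
\item On every other line the same particle moves at each step.
\end{itemize}
So each step is an isomorphism. The composite fixes the classes $e_{p_j}-e_{p_{j+1}}$. It thus preserves these $(-2)$-curves and descends to $S(\theta_-)\simeq S(\theta_+)$.
\end{proof}

\subsection{The three cobordisms}

A \emph{level} is a pair $(S,L)$ with $L\in\Cl(S)$ generating the local class groups on $U$. The complement $L^\times$ of the zero section is then smooth over $U$.

A \emph{cobordism} from $(S_-,L_-)$ to $(S_+,L_+)$ is a compact complex orbifold $W$ with a $\C^*$-action, of the following kind. It contains, as invariant open sets, $L_-^\times$ with its zero section $S_-$ and $L_+^\times$ with its section at infinity $S_+$. The surfaces $S_-$ and $S_+$ are disjoint. Near $\Delta$ the two levels are identified by a normalized isomorphism, and there the two open sets form a $\Pone$-bundle. The complement $W^\circ$ of $S_\pm$ and of the divisor over $\Delta$ is smooth.

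\begin{lemma}[Splitting and merging]\label{lem:flip}
Let $(S,L)$ be a level with $\theta_0=\theta_{0'}$, $b_0=\alpha$ and $b_{0'}=1$. Let $(S_*,L_*)$ be the level with $0,0'$ merged. If $0'$ precedes $0$, there is a cobordism from $(S_*,L_*)$ to $(S,L)$. If $0$ precedes $0'$, there is one in the opposite direction. In each case $W^\circ$ has exactly one fixed point, and $W^\circ\setminus L^\times|_U$ is a smooth curve.
\end{lemma}

\begin{proof}
The map $S\to S_*$ is a crepant partial resolution of an $A_{a'-1}$ point. Its exceptional curve $E$ contains an $A_{a-1}$ point and an $A_1$ point. If $0'$ is first, then $E=e_{0'}-e_0$ and
\[
 L\cdot E=\alpha/a-1/2=-1/(2a).
\]
Let $\C^*$ act on $\C^3$ with weights $(a,2,-a')$. The quotient of $\{z_3\neq0\}$ is the $A_{a'-1}$ point. The quotient of $\{(z_1,z_2)\neq0\}$ is this partial resolution, and the $\C^*$-bundle has degree $-1/(2a)$ on $E=\mathbb P(a,2)$. The class group near $E$ is $\Z^2/\Z(a,2)\simeq\Z$, so this bundle agrees with $L^\times$ near $E$.

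Add the zero section of the first bundle and the section at infinity of the second. This gives a toric variety whose fan has support $\R_{\geq0}^3+\R(a,2,-a')$, so it is proper over the $A_{a'-1}$ singularity. Glue its part over a neighbourhood of the singular point to the projective completion of $L_*$ over the rest of $S_*$.

If $0$ is first, then $L\cdot E=1/(2a)$, and we use the opposite weights.
\end{proof}

\begin{lemma}[A hyperbolic tangle]\label{lem:tangle}
For some odd $a\geq3$ there is a non-elementary discrete group $\Gamma\subset SL_2(\C)$, with $-I\notin\Gamma$, such that $M=(\Hh^3\cup\Omega)/\Gamma$ is compact and has the following form. Its underlying space $|M|$ is $N$ minus an open ball. Its singular set consists of two disjoint proper arcs, of orders $a$ and $a+2$.
\end{lemma}

\begin{proof}
Myers \cite{Myers} proves that a proper one-manifold in a compact connected orientable three-manifold, meeting each boundary sphere at least twice, is homotopic to one with excellent exterior. This means that the exterior is irreducible and boundary-irreducible and contains no essential annulus or torus. Apply this to two arcs in $N$ minus a ball, and double the exterior along its four-holed sphere. The result is an irreducible, atoroidal and anannular link exterior. By Thurston's hyperbolization theorem \cite{Thurston} it is hyperbolic, and the doubling reflection may be taken to be an isometry.

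By the hyperbolic Dehn filling theorem \cite{Thurston,BP}, filling the two meridians with orders $a$ and $a+2$ gives a closed hyperbolic orbifold for all large $a$. The deformation is determined by the filling coefficients, which the reflection preserves, so the reflection remains an isometry. One half is thus a compact hyperbolic orbifold with totally geodesic boundary. For odd $a$ its holonomy group has no $2$-torsion, so it lifts to $SL_2(\C)$ by \cite{Culler}.
\end{proof}

From now on we use this $a$. We place the lines of particles $1,2,3,4$ at the cone points of $\Omega/\Gamma$ of the corresponding orders. Then $\mathbf C=\Omega/\Gamma$ for $C=v_1$.

\begin{proposition}[The Kleinian cobordism]\label{prop:plug}
Let $C=v_1$ and let $\theta_\pm$ be as in Lemma~\ref{lem:exchange}, with distinct positions on each line. Let $(S(\theta_-),L_-)$ be a level with $L_-\cdot\bar C=-C^2/2$ and $2b_p\equiv1\pmod{a_p}$ for $p=1,\ldots,4$. There is a cobordism $W$ from this level to $(S(\theta_+),L_-+\bar C)$. The manifold $W^\circ$ is the union of $\Gamma\backslash SL_2(\C)$ and the $\C^*$-bundles over the unselected curves in $U$. There is a continuous map $W\to|M|$ sending $S_\pm$ into the boundary.
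\end{proposition}

\begin{proof}
Let $P\to\Pone\times\Pone$ be the projective completion of $\xi^*\mathcal O(1)$. Send a matrix in $SL_2(\C)$ with columns $(u,w)$ to the linear form $\det(\cdot,w)$ on the line $[u]$, over $(\xi,\eta)=([u],[w])$. This identifies $SL_2(\C)$ with the complement in $P$ of the two sections and of the fibres over the diagonal. A scalar $t$ acts by $(t^{-1}u,tw)$, and the orbit projects to the geodesic from $\xi$ to $\eta$ in $\Hh^3=SL_2(\C)/SU(2)$.

The projection extends to a continuous equivariant map $P\to\Hh^3\cup\Pone$. It equals $\xi$ on the zero section, $\eta$ on the section at infinity, and $\xi=\eta$ over the diagonal. This map is proper. So $\Gamma$ acts properly discontinuously and cocompactly on the preimage of $\Hh^3\cup\Omega$. The quotient $W'$ is a compact orbifold mapping to $M$. Its two sections are $R_-$ and $R_+$, and it contains a $\Pone$-bundle over $O$.

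The surface $R_-\setminus\Delta$ is an affine line bundle over $\mathbf C$, so its class group is $\Pic(\mathbf C)$. A class there is determined by its degree and its residues at the cone points. The hypotheses say that $2L_-$ restricts to $-K_{\mathbf C}$. Since $\Pic(\mathbf C)$ has no $2$-torsion, $L_-$ restricts to $\xi^*\mathcal O(1)$.

Replace the $\Pone$-bundle over $O$ by the projective completion of $L_-$ over the preimage of $O$ in $S(\theta_-)$. This changes $W'$ only along a compact divisor. By Lemma~\ref{lem:exchange}, the resulting compact orbifold $W$ has sections $S(\theta_-)$ and $S(\theta_+)$. It maps to $|M|$ because the replaced divisor maps to $\partial M$ through the diagonal.

The outgoing bundle $L_+$ has the same degrees as $L_-$ on $\Delta$ and on the unselected curves. Off the diagonal, $\xi^*\mathcal O(1)\simeq\eta^*\mathcal O(-1)$, so $L_+\cdot\bar C=C^2/2$. These intersection numbers force $L_+=L_-+\bar C$.
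\end{proof}

\section{Global compactification}\label{sec:global}

\subsection{Closing the cycle}

Take the cycle, the periods $\theta^t$ and the classes $L_t$ of Proposition~\ref{prop:periods}. Put $0$ before $0'$ in $\theta^6$, and $0'$ before $0$ in $\theta^8$. These are the orders required by moves 6 and 9 in Lemma~\ref{lem:exchange}. Extend $L_0$ to $S(\theta^0)$ in any way.

By (L2), Proposition~\ref{prop:plug} realizes move 1 by a cobordism $W_1$. By (L3), Lemma~\ref{lem:flip} gives a merging cobordism $W_2$ after move 6 and a splitting cobordism $W_3$ after move 8. All moves after the first are realized by normalized isomorphisms, by Corollary~\ref{cor:iso}.

Multiplication by $-1$ on the fibres of $F$, followed by the relabelling $\pi$, is an isomorphism $S(\theta^n)\simeq S(\theta^0)$. It fixes $\Delta$ pointwise and acts by $-1$ on $\mathcal N$. It takes $L_n$ to $L_0$ on $U$. It also does so on $S$, because every step preserves the degree on $\Delta$ and $\Delta^2\neq0$.

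The outgoing level of each $W_j$ is thus the incoming level of the next, cyclically. At each such level choose a Hermitian metric on $L$ and a large $R$. Remove $\{|w|\geq2R\}$ from one cobordism and $\{|w|\leq1/(2R)\}$ from the next. Identify the two collars by multiplication by a scalar of modulus $R^{-2}$.

This gives a compact complex orbifold $\overline X$ with a circle action. The divisors over $\Delta$ join to form a divisor $\mathcal D$, and $X^\circ=\overline X\setminus\mathcal D$ is smooth. A neighbourhood of $\mathcal D$ is the quotient of a neighbourhood of $L^\times|_\Delta$ by a bundle automorphism $G$. In orbifold coordinates with $\Delta=\{z=0\}$,
\begin{equation}\label{eq:return}
 G(x,z,w)=\bigl(x+O(z),\ -z+O(z^2),\ \kappa w(1+O(z))\bigr),
\end{equation}
where the error terms are holomorphic functions of $(x,z)$. The multiplier $\kappa$ is constant because $\Delta$ is compact. By adjusting one gluing scalar we make $\kappa$ any sufficiently large real number.

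\subsection{The logarithmic transform}

The normal bundle of $\mathcal D$ is $(\mathcal N\times_\Delta L^\times)/\langle(-1,\kappa)\rangle$. On the complement of its zero section, $\tau\in\C/\Z$ acts freely by
\[
 (z,w)\longmapsto(e^{\pi i\tau}z,\ \kappa^\tau w).
\]
The locus $|z|=|w|=1$ meets each orbit once. The quotient is therefore a smooth compact complex surface $\mathcal E$, which is a principal circle bundle over $\Sigma$.

An $S^1$-equivariant tubular neighbourhood identifies the end of $X^\circ$ with $\mathcal E\times\{0<|\zeta|<\varepsilon\}$, where $\zeta=e^{2\pi i\tau}$. Adding $\mathcal E\times\{0\}$ gives a closed topological manifold
\[
 X=X^\circ\cup(\mathcal E\times D^2).
\]
The germ $G$ need not be linearizable, so we must prove that this filling is holomorphic. The argument is related to the compactification of asymptotically cylindrical complex manifolds in \cite{HHN}.

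\begin{proposition}\label{prop:fill}
The complex structure of $X^\circ$ extends to $X$, with $\mathcal E$ as a smooth divisor. The circle action extends to a holomorphic $\C^*$-action with exactly two fixed points.
\end{proposition}

\begin{proof}
Near a given orbit, rescale $z$ and write $z=e^{\pi i\tau}$, $w=\kappa^\tau e^s$ and $y=(x,s)$. Then $y$ is a holomorphic coordinate on $\mathcal E$. Work on the strip $-\frac14<\operatorname{Re}\tau<\frac54$, with $\operatorname{Im}\tau$ large and $y$ in a small ball. The corresponding part of $X^\circ$ is this strip with its sides glued by $G$. By \eqref{eq:return},
\[
 G(\tau,y)=(\tau+1,y)+\varphi(x,z),
\]
with $\varphi$ holomorphic and $\varphi(x,0)=0$. The tubular neighbourhood map is $\mathrm{id}+O(|z|)$ in these coordinates.

Fix a large integer $l$. Consider
\[
 \Theta(\tau,y)=(\tau,y)+\sum_{j=1}^{l}z^jQ_j(\tau,x),
\]
with $Q_j$ polynomial in $\tau$ and holomorphic in $x$. Put $\mathcal R=\Theta\circ G-\Theta-(1,0)$. The coefficient of $z^j$ in $\mathcal R$ is
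\[
 (-1)^jQ_j(\tau+1,x)-Q_j(\tau,x)
\]
plus a polynomial in $\tau$ determined by $Q_1,\ldots,Q_{j-1}$. Both operators $Q(\tau)\mapsto\pm Q(\tau+1)-Q(\tau)$ are surjective on polynomials. So we can choose the $Q_j$ successively to make $\mathcal R=O(|z|^l)$, together with all its derivatives in $(\tau,y)$.

Let $\chi(\operatorname{Re}\tau)$ be a cutoff equal to $1$ up to $\frac13$ and to $0$ from $\frac23$ on. Then $\Theta'=\Theta+\chi\mathcal R$ satisfies $\Theta'\circ G=\Theta'+(1,0)$ on the overlap. It tends to the identity in $C^1$ as $\operatorname{Im}\tau\to\infty$. Hence it gives smooth coordinates $(\zeta,y)$ on this part of $X^\circ$, and these extend to a topological chart of $X$ across $\mathcal E$.

In this chart the complex structure differs from the standard one by $O(|\zeta|^{l/2})$, together with all derivatives in $\log\zeta$ and $y$. For large $l$ it extends across $\zeta=0$ with as many continuous derivatives as we wish, and it is standard along $\zeta=0$. The extension is integrable by continuity. The Newlander--Nirenberg theorem \cite{NN} gives holomorphic coordinates in which $\mathcal E$ is a smooth hypersurface with its given complex structure.

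Transitions between these charts are continuous, and holomorphic off $\mathcal E$. They are holomorphic by Riemann's extension theorem. For the same reason the circle acts holomorphically on $X$, and the action complexifies because $X$ is compact. Its fixed points are those of $W_2^\circ$ and $W_3^\circ$.
\end{proof}

\section{Algebraic dimension and moduli}\label{sec:moduli}

\begin{proposition}\label{prop:moduli}
The threefold $X$ has algebraic dimension zero and is not in Fujiki's class $\mathcal C$. As $\kappa$ varies, each biholomorphism class occurs at most countably often.
\end{proposition}

\begin{proof}
Every $\R_{>0}$-orbit of $\Gamma\backslash SL_2(\C)$ meets the retained part of $W_1$ in a nonempty interval. The $\C^*$-action therefore extends the inclusion of that part to a local biholomorphism $\Gamma\backslash SL_2(\C)\to X$. The group $\Gamma$ is non-elementary, hence Zariski dense. By Huckleberry--Margulis \cite{HM}, the quotient of a complex semisimple group by a Zariski dense discrete subgroup contains no analytic hypersurface. So every meromorphic function on $X$ is constant.

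The surface $\mathcal E$ has $b_1=1$, so it is not in class $\mathcal C$. This class is closed under passage to submanifolds, so $X$ is not in it either.

The map $\mathcal E\to\Delta$ is an elliptic fibration with general fibre $\C^*/\kappa^{2\Z}$. Since $\Delta$ is a hyperbolic orbifold, every elliptic curve in $\mathcal E$ is a fibre. So $\mathcal E$ determines $\kappa$ up to countably many choices. A compact complex manifold of algebraic dimension zero has only finitely many irreducible hypersurfaces \cite{Krasnov}. The last assertion follows.
\end{proof}

\begin{remark}
For $N=S^3$ and $B=0$, Theorem~\ref{thm:top} below shows that $X$ is a six-sphere. It contains the non-K\"ahler surface $\mathcal E$ of Kodaira dimension one. Such surfaces are missing from the list in \cite[Theorem~5.2]{Peternell}, which is deduced there from $c_1=c_2=0$ by surface classification. These conditions do not exclude $\mathcal E$: its canonical bundle is the pullback of $\mathcal N^{-1}$, which is topologically trivial on $\Sigma$.
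\end{remark}

\section{Topology of the threefolds}\label{sec:top}

Coefficients are integral. Write $\mathcal W_j$, $\mathcal Y^\circ$ and $\mathcal Y$ for the Borel constructions of the circle actions on $W_j^\circ$, $X^\circ$ and $X$. The Borel construction of $L^\times|_U$ has the homotopy type of the orbifold $U$, described in Lemma~\ref{lem:level}.

\subsection{The cobordisms}

By Lemma~\ref{lem:flip}, $\mathcal W_2$ and $\mathcal W_3$ differ from their unmerged levels in real codimension four. So they are simply connected, with $H^2=\Lambda$ and $H^3=0$. Restriction to the merged level is the quotient map $\Lambda\to\Lambda_*$, since the two levels agree off the contracted curve.

\begin{lemma}[Topology of the Kleinian cobordism]\label{lem:plugtop}
The group $\pi_1(\mathcal W_1)$ is $\pi_1(N)$, and $H^3(\mathcal W_1)$ is torsion-free. Restriction to the two levels, $H^2(\mathcal W_1)\to\Lambda\oplus\Lambda$, has kernel $H^2(N)$. Its image consists of the pairs $(D,D+\rho C)$, with $\rho\in\Z$, that satisfy the equation of move 1.
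\end{lemma}

\begin{proof}
Let $\mathcal T$ be the Borel construction of $\Gamma\backslash SL_2(\C)$. It is an $S^2$-bundle over $B\Gamma$. Adding the divisors of Proposition~\ref{prop:plug} kills their meridians. The meridian for a particle $p$ on line $i$ is the $a_p$th power of the loop around $x_i$ in $\mathbf C$. The line of each cone point has an unselected base, so exactly the meridians of the two arcs are killed. Thus $\pi_1(\mathcal W_1)=\pi_1(|M|)=\pi_1(N)$.

The Leray spectral sequence of $B\Gamma\to|M|$ gives $H^3(\Gamma)=0$ and
\[
 0\longrightarrow H^2(N)\longrightarrow H^2(\Gamma)\longrightarrow\Z/a\oplus\Z/a'\longrightarrow0 .
\]
Restriction to $H^2(\mathbf C)=\Pic(\mathbf C)$ kills $H^2(N)$. It is injective on the quotient, as one sees at the cone points. Since $\gcd(a,a')=1$, the degree-zero subgroup of $\Pic(\mathbf C)$ has order $aa'$. So $H^2(\Gamma)$ maps onto that subgroup, with kernel $H^2(N)$.

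Let $\mathbf t$ be the generator of $H^2(BS^1)$ that restricts to $L$ on each level. It generates $H^2$ of the fibre $S^2=SU(2)/S^1$. By Leray--Hirsch,
\[
 H^2(\mathcal T)=H^2(\Gamma)\oplus\Z\mathbf t,\qquad H^3(\mathcal T)\simeq H^1(\Gamma).
\]
Let $I$ be the set of unselected particles. The Gysin sequence shows that $H^3(\mathcal W_1)$ injects into the torsion-free group $H^3(\mathcal T)$. It also gives an exact sequence
\[
 0\to\Z^I\to H^2(\mathcal W_1)\to H^2(\mathcal T)\to0,
\]
which maps to the sequence $0\to\Z^I\to\Lambda\to\Pic(\mathbf C)\to0$ of the incoming level.

A class on $\mathcal W_1$ is therefore a triple $(D,y,\rho)\in\Lambda\oplus H^2(\Gamma)\oplus\Z$ with $D-\rho L_0=y$ in $\Pic(\mathbf C)$. Such a $y$ exists exactly when $(D-\rho L_0)\cdot C=0$, which is the move equation. It is unique up to $H^2(N)$.

The classes of $H^2(N)$ are pulled back from $|M|$, so they vanish on both levels. Modulo these, $H^2(\mathcal W_1)$ is rationally spanned by $\mathbf t$ and $\Z^I$. For those classes the outgoing restriction is $D+\rho C$, by Proposition~\ref{prop:plug}. Since $\Lambda$ is torsion-free, this holds for all classes.
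\end{proof}

\subsection{Fundamental group and integral homology}

\begin{theorem}\label{thm:top}
We have $\pi_1(X)\simeq\pi_1(N)$, $H_2(X)\simeq\Z^{b_1(N)}\oplus B$ and $e(X)=2$.
\end{theorem}

\begin{proof}
The two fixed points give $e(X)=2$. They also make the circle orbits null-homotopic, so $\pi_1(X)=\pi_1(\mathcal Y)$.

The space $\mathcal Y^\circ$ is a cyclic union of the $\mathcal W_j$ along three simply connected levels, and $\mathcal Y\simeq\mathcal Y^\circ\cup(\Sigma\times D^2)$. The circle $\partial D^2$ crosses each level once. Hence $\pi_1(\mathcal Y^\circ)=\pi_1(N)*\Z$, and the filling kills the second factor.

Consider the Mayer--Vietoris sequence
\[
 0\to H^2(\mathcal Y^\circ)\to\bigoplus_jH^2(\mathcal W_j)
 \xrightarrow{\ \phi\ }\Lambda\oplus\Lambda_*\oplus\Lambda
 \to H^3(\mathcal Y^\circ)\to H^3(\mathcal W_1),
\]
where the last summand $\Lambda$ belongs to $S(\theta^0)$. Let $\mathcal S$ be the group of integral solutions $(D_0,(\rho_t),\sigma)$ of the move equations, and define $V:\mathcal S\to\Lambda_c$ by $V=\pi D_n-D_0$. The move equations are jointly surjective onto $\Z^n$: the first contains $a'b_1+ab_3$, and each later one contains its own $-\rho_t$. Therefore
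\[
 \ker V=\ker\Psi\simeq\Z,\qquad \Lambda_c/V(\mathcal S)\simeq\coker\Psi\simeq B .
\]

The first two components of $\phi$ are jointly surjective, because $H^2(\mathcal W_2)$ and $H^2(\mathcal W_3)$ map onto the cohomology of their incoming levels. By Lemma~\ref{lem:plugtop} and Corollary~\ref{cor:iso}, their common kernel is an extension of $\mathcal S$ by $H^2(N)$. On it the third component is $V$. So $H^2(\mathcal Y^\circ)$ has rank $b_1(N)+1$, and the torsion subgroup of $H^3(\mathcal Y^\circ)$ is the finite group $\Lambda/V(\mathcal S)$.

Since $H^1(\Sigma)=0$, the Gysin sequence of $\Sigma\subset\mathcal Y$ gives exact sequences
\[
 H^1(\mathcal Y^\circ)\to H^0(\Sigma)\to H^2(\mathcal Y)\to H^2(\mathcal Y^\circ)\to0,
\]
\[
 0\to H^3(\mathcal Y)\to H^3(\mathcal Y^\circ)\to H^2(\Sigma).
\]
The first arrow is onto, by the class dual to a level. So $H^2(\mathcal Y)$ has rank $b_1(N)+1$. Comparison with the Mayer--Vietoris sequence of $\Sigma\times\partial D^2$ shows that, on $\Lambda/V(\mathcal S)$, the last arrow is restriction to $\Sigma$ up to sign. By Lemma~\ref{lem:level}, the torsion of $H^3(\mathcal Y)$ is $\Lambda_c/V(\mathcal S)\simeq B$. Universal coefficients give
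\[
 H_2(\mathcal Y)\simeq\Z^{b_1(N)+1}\oplus B .
\]

Finally, the circle bundle $X\to\mathcal Y$ has the exact sequence
\[
 H_1(\mathcal Y)\to H_2(X)\to H_2(\mathcal Y)\to\Z\to0 .
\]
The first map sweeps a loop by the circle action. All loops can be taken in the image of $\Gamma\backslash SL_2(\C)$. There the circle action extends to the right action of $SU(2)$, in which the circle bounds a disc. So the first map is zero, and $H_2(\mathcal Y)\simeq H_2(X)\oplus\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Blow up fixed points of $X$ a total of $r-1$ times. Each blow-up preserves the action, the fundamental group and the torsion, adds $\Z$ to $H_2$, and adds $2$ to $e$. The identity $e=2-2b_1+2b_2-b_3$ gives $b_3=0$, so $H_3\simeq B$ by Poincar\'e duality. This proves (i) and (ii).

The blow-ups avoid $\mathcal E$, so the proof of Proposition~\ref{prop:moduli} still applies. It gives (iii) and uncountably many biholomorphism classes. There are only countably many closed smooth six-manifolds, so one of them carries uncountably many of these structures.
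\end{proof}

\paragraph{Further questions.}
By Kervaire \cite{Kervaire}, a finitely presented group $G$ is the group of a smooth integral homology six-sphere exactly when $H_1(G)=H_2(G)=0$. We do not know whether every such group occurs for a complex threefold, since our method produces only three-manifold groups. We have also not determined the diffeomorphism type of $X$ in general. For $B=0$ and $r=1$, it has the fundamental group and homology of the spun manifold $\partial\bigl((N\setminus\operatorname{int}D^3)\times D^4\bigr)$.

\end{document}
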